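# Palm distributions and number variance for Coulomb and Riesz gases, with a proof of the surface law in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of particles of the three-dimensional Coulomb gas in a ball of radius $R$ has variance $O(R^2)$, at every temperature and uniformly in the size of the system. This is the surface law long predicted in statistical physics, and the order is sharp. It holds on the torus, on the sphere $\mathbb S^3$ and, after averaging over the centre of the ball, in a confining potential.

The first part uses reduced Palm distributions to show that the locally averaged potential of a periodic Riesz gas has bounded moments, in every dimension $d$ and for every exponent $0<s<d$. The second part deduces the variance bound $O(R^{\max(2s,d-1)})$, and hyperuniformity whenever $s\le d/2$.

## 1 Introduction

### 1.1 Aim and motivation

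How much does the number of particles in a large ball fluctuate when the particles repel each other by Coulomb's law? For a Poisson process the variance is proportional to the volume. A stationary point process is called *hyperuniform* if the variance is of smaller order than the volume; see [9]. For the Coulomb gas, Martin and Yalcin [13] and Jancovici, Lebowitz and Manificat [8] predicted that the variance has the order of the surface area. We prove this in the physical dimension three, with no restriction on the temperature.

More generally, we consider periodic Riesz gases of unit intensity with interaction $|x|^{-s}$, $0<s<d$. The Coulomb case is $s=d-2$. Writing $X(B_R)$ for the number of points in a ball of radius $R\ge1$, we show that
$$\operatorname{Var}X(B_R)\le C R^{\max(2s,\,d-1)}. \tag{1.1}$$
This is the optimal order when $s\le(d-1)/2$. At $s=d/2$ we still obtain hyperuniformity of every infinite-volume limit. That case includes the Coulomb gas in $\mathbb R^4$ and the planar electron gas with interaction $1/|x|$.

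Palm distributions on the sphere are treated by Møller and Rubak [14]. If a point process on a compact homogeneous space has an invariant density $f$, its reduced Palm distribution at $x$ has density $f(\,\cdot\cup\{x\})/\rho$, and symmetry makes the intensity $\rho$ a known constant. They combine this with harmonic expansions of invariant kernels to study summary statistics and determinantal processes. For a Gibbs density, the same formula gives exponential moments of the potential. A harmonic expansion then turns a bound on the potential into (1.1).

Section 2 defines the model. The first part of the paper (Section 3) bounds the potential, and the second part (Section 4) treats the number variance. Section 5 lists what remains open. One deterministic inequality is proved in Appendix A.

### 1.2 Related work

The derivation in [13] assumes decay of correlations, and screening results such as [7] require weak coupling. Chatterjee [4] proved the surface law up to logarithms for a hierarchical version of the three-dimensional gas; see also [6]. Leblé [11] proved hyperuniformity of the planar Coulomb gas, and Boursier [3] obtained sharp results for Riesz gases with $d=1$.

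For the Coulomb gas with $d\ge3$, Serfaty [17] used the local laws of [1] to bound the fluctuations of *smooth* statistics at scale $R$ by $O(R^{d-2})$. Peilen and Serfaty [16] extended such results to $d-2<s<d$. The work closest to ours is that of Lachièze-Rey [10], who transfers variance bounds from smooth statistics to balls.

With the input from [17], a transfer of this kind gives $R^2\log R$ for $d=3$, because each dyadic scale may contribute $R^2$. For $d=4$ it gives only the volume order. Our bound on the potential controls the sum over all scales at once. To our knowledge, the results for $d=3,4$ at arbitrary temperature are new, as are the microscopic moment bounds of Theorem 1 for $0<s<d-2$.

Several ingredients have earlier sources:

- Identity (3.1) is Widom's insertion formula [20].
- Inserting or moving one particle has been used for Riesz and Coulomb gases in [5, 12, 19]. Thoma [19] combines it with the mean value inequality, following an idea of Lieb.
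- Induction from large to small scales is the usual route to local laws [1], although we need no screening construction.
- Stationary potentials are related to spectral measures in [18].
- Our lower bound is the argument of Beck [2] and Montgomery [15].

## 2 Riesz gases on the torus

Fix $d\ge1$, $0<s<d$ and $\beta>0$, and put
$$\alpha=(d-s)/2,\qquad \lambda=\min(\beta,1).$$
Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d,s,\lambda$.

Let $\mathbb T=(\mathbb R/L\mathbb Z)^d$, where $L^d=N\ge2$ is an integer. Functions and measures on $\mathbb T$ are identified with periodic ones on $\mathbb R^d$. Convolutions and unmarked integrals are over $\mathbb R^d$.

Let $p_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$, and let $P_t$ be its periodization. Since $\int_0^\infty p_t(x)t^{\alpha-1}dt$ is a constant multiple of $|x|^{-s}$, the periodic Riesz kernel is, up to a factor absorbed in $\beta$,
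$$g(x)=\int_0^\infty\bigl(P_t(x)-1/N\bigr)\,t^{\alpha-1}\,dt .$$
It has mean zero, and for $s=d-2$ it is the Green function of $\mathbb T$. The *Riesz gas* is $X=\sum_{i=1}^N\delta_{x_i}$, where $(x_1,\dots,x_N)\in\mathbb T^N$ has density proportional to
$$\exp\Bigl(-\beta\sum_{i<j}g(x_i-x_j)\Bigr).$$
It is stationary with intensity one.

Split the kernel as $g=g_0+g_1-1/(\alpha N)$, where
$$g_0=\int_0^1P_t\,t^{\alpha-1}dt\ge0,\qquad g_1=\int_1^\infty(P_t-1/N)\,t^{\alpha-1}dt .$$
The kernel $g_1$ is positive semi-definite. With $k$ ranging over $(2\pi/L)\mathbb Z^d$,
$$P_t(0)-1/N=N^{-1}\sum_{k\ne0}e^{-t|k|^2}\le Ct^{-d/2}.$$
As $s>0$, there is therefore a constant $b=b(d,s)$ with
$$g_1(0)+1/\alpha\le b. \tag{2.1}$$

Let $\nu=X-dx$ and $\nu_t=p_t*\nu\ge-1$. The *potential* $h$, its long-range part $u$ and its short-range part $v$ are
$$h(x)=\sum_jg(x-x_j),\qquad u(x)=\sum_jg_1(x-x_j),\qquad v(x)=\sum_jg_0(x-x_j).$$
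Thus
$$h=u+v-1/\alpha,\qquad u=\int_1^\infty\nu_t\,t^{\alpha-1}dt .$$
For $k\ne0$, the Fourier coefficients of $\nu$ are $c_k=N^{-1}\sum_je^{-ik\cdot x_j}$, and those of $h$ are $\Gamma(\alpha)|k|^{-2\alpha}c_k$.

## 3 Palm distributions and the potential

Section 3.1 shows that the potential is rarely very negative at a fixed location, and that its long-range part is rarely very positive at a typical particle. Section 3.2 combines these two one-sided statements.

### 3.1 Palm distribution of a Riesz gas

Keep $\mathbb T$ and $g$ fixed, and let $\mathrm E_n$ refer to the gas with $n$ points. Define $h$ and $u$ by the same sums as before, and put
$$Z_n=N^{-n}\int_{\mathbb T^n}e^{-\beta\sum_{i<j}g(x_i-x_j)}\,dx,\qquad w_i=\sum_{j\ne i}g(x_i-x_j).$$
The intensity is constant. Hence the reduced Palm distribution at $x$ of the $n$-point gas has density $(Z_{n-1}/Z_n)e^{-\beta h(x)}$ with respect to the $(n-1)$-point gas. Integrating this density and its reciprocal gives
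$$\mathrm E_{n-1}\,e^{-\beta h(x)}=\frac{Z_n}{Z_{n-1}},\qquad \mathrm E_n\,e^{\beta w_1}=\frac{Z_{n-1}}{Z_n}. \tag{3.1}$$
Both identities also follow directly from Fubini's theorem and translation invariance.

Average the first identity over $x\in\mathbb T$. Since $h$ has mean zero, Jensen's inequality gives $Z_n/Z_{n-1}\ge1$.

For $n\le N+1$, (2.1) and $g_0\ge0$ give
$$w_i\ge u(x_i)-b. \tag{3.2}$$
Moreover $\sum_iu(x_i)\ge0$, because $g_1$ is positive semi-definite. By exchangeability $\mathrm E_nw_1\ge-b$. Jensen's inequality in the second identity now gives $Z_n/Z_{n-1}\le e^{\beta b}$.

Use the first identity with $n=N+1$, and the second with $n=N$ together with (3.2). One more application of Jensen's inequality replaces $\beta$ by $\lambda$, and we obtain the following.

**Proposition 1.** *For the Riesz gas with $N$ points and every $x$,*
$$\mathrm E\,e^{-\lambda h(x)}\le e^{b},\qquad \mathrm E\,e^{\lambda u(x_1)}\le e^{b}.$$

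Apart from stationarity and exchangeability, this is all we use about the Gibbs distribution on the torus.

### 3.2 Two-sided bounds

#### 3.2.1 Local averages

Let
$$\chi_R(x)=c\,R^\alpha(R^2+|x|^2)^{-(d+\alpha)/2},\qquad m_R=\chi_R*|h|,$$
with $c$ chosen so that $\int\chi_R=1$. Directly from the formula,
$$\chi_r\le(R/r)^d\chi_R,\qquad \chi_R\le(R/r)^\alpha\chi_r\qquad(r\le R), \tag{3.3}$$
$$\chi_R(x+y)\le C(1+|y|/R)^{d+\alpha}\chi_R(x),\qquad |\partial^j\chi_R|\le C_jR^{-|j|}\chi_R . \tag{3.4}$$

We use the following standard fact, which is proved by a dyadic decomposition near $k=0$. If $F(k)=F_1(k)+|k|^{2\alpha}F_2(k)$ with $F_1,F_2$ Schwartz functions, then the inverse Fourier transform of $F$ is $O((1+|x|)^{-d-2\alpha})$. Consequently the Fourier multiplier $F(rk)$ maps $h$ to a function bounded pointwise by $C_F\,m_r$.

Let $\Gamma(\alpha,z)=\int_z^\infty e^{-t}t^{\alpha-1}dt$. It equals $\Gamma(\alpha)$ minus $z^\alpha$ times an entire function, and it decays like $z^{\alpha-1}e^{-z}$ together with its derivatives. So the fact applies to
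$$|k|^{2\alpha}e^{-|k|^2},\qquad \Gamma(\alpha,|k|^2),\qquad e^{|k|^2/2}\Gamma(\alpha,|k|^2).$$
It gives, for all $t,\tau>0$,
$$|\nu_t|\le Ct^{-\alpha}m_{\sqrt t},\qquad |u|\le Cm_1, \tag{3.5}$$
$$\int_\tau^\infty\nu_t\,t^{\alpha-1}dt=p_{\tau/2}*\tilde u_\tau\quad\text{with}\quad|\tilde u_\tau|\le Cm_{\sqrt\tau}. \tag{3.6}$$

By (3.5), the points are nearly uniform at scale $R$ when $m_R$ is small compared with $R^{2\alpha}$. The next proposition says that such smallness improves itself, up to the two quantities controlled by Proposition 1. It holds for every configuration and is proved in Appendix A. We write $h_-=\max(-h,0)$.

**Proposition 2.** *There are $a_0\in(0,1)$ and $C_0$, depending only on $d,s$, with the following property. Suppose that $0<a\le a_0$, $R^2\ge2a^{-1/(4d)}$, $x\in\mathbb R^d$, and*
$$m_R(y)\le aR^{2\alpha}(1+|y-x|/R)^{\alpha/4}\qquad\text{for all }y\in\mathbb R^d. \tag{3.7}$$
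*Then $\chi_R*X(x)\le C_0$ and*
$$m_R(x)\le\chi_R*(uX)(x)+2\,\chi_R*h_-(x)+C_0+C_0\,a^{3/2}R^{2\alpha}. \tag{3.8}$$

#### 3.2.2 Descent through the scales

Consider the stationary random measure
$$M=e^{\lambda u}X+e^{-\lambda h}\,dx,$$
and let $W=\chi_1*M(0)$. Proposition 1 gives $\mathrm EW\le2e^b$.

Fix $\varepsilon>0$ so small that $a=4^d\varepsilon$ satisfies $a\le a_0$ and $C_0a^{3/2}\le\varepsilon/2$. Put $D=8d/\alpha$. Let $R_0$ be the least power of two with
$$R_0^{2\alpha}\ge C_1\log(2+W),$$
where the constant $C_1$ is chosen below and is at least large enough that $R_0^2\ge2a^{-1/(4d)}$. We claim that
$$m_R(x)\le\varepsilon R^{2\alpha}\quad\text{for all powers of two }R\ge R_0\text{ and all }|x|\le R^D. \tag{3.9}$$

The function $m_1$ is continuous and periodic, and $m_R\le R^\alpha\sup m_1$ by (3.3). So (3.9) holds for all sufficiently large $R$, and we argue by downward induction. Suppose it holds at all scales larger than some $R\ge R_0$, and let $|x|\le R^D$.

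Given $y\in\mathbb R^d$, let $R'\ge2R$ be the least power of two with $|y|\le R'^D$. Either $R'=2R$, or $(R'/2)^D<R^D+|y-x|$. In both cases
$$R'/R\le2(1+|y-x|/R)^{1/D}.$$
By (3.3), the induction hypothesis and $d+2\alpha\le2d$,
$$m_R(y)\le(R'/R)^{d}\,\varepsilon R'^{\,2\alpha}\le4^d\varepsilon R^{2\alpha}(1+|y-x|/R)^{\alpha/4}.$$
This is (3.7), so Proposition 2 applies.

Put $z=\varepsilon R^{2\alpha}/(4(C_0+2))$. We have
$$u\le z+\lambda^{-1}e^{\lambda(u-z)},\qquad h_-\le z+\lambda^{-1}e^{\lambda(-h-z)}.$$
Inserting these bounds in (3.8) and using $\chi_R*X(x)\le C_0$ gives
$$m_R(x)\le\tfrac34\varepsilon R^{2\alpha}+C_0+2\lambda^{-1}e^{-\lambda z}\,\chi_R*M(x).$$
By (3.3) and (3.4), $\chi_R*M(x)\le CR^{D(d+\alpha)+\alpha}\,W$. Also $W\le\exp(R^{2\alpha}/C_1)$. If $C_1$ is large enough, the last two terms therefore add up to at most $\varepsilon R^{2\alpha}/4$. This proves (3.9).

In particular,
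$$m_1(0)\le R_0^d\,m_{R_0}(0)\le R_0^{d+2\alpha}\le C\bigl(\log(2+W)\bigr)^{(d+2\alpha)/(2\alpha)},$$
so $m_1(0)$ has a stretched exponential moment.

Three other quantities are controlled by it. By (3.5), $|u(0)|\le Cm_1(0)$ and
$$X(B_1)\le C(1+\nu_1(0))\le C(1+m_1(0)).$$
For a Schwartz function $\varphi$, the multiplier fact gives $|\int\varphi(x/R)\,\nu(dx)|\le C_\varphi R^sm_R(0)$. For $R\ge1$, (3.4) gives $m_R\le C\chi_R*m_1$, so stationarity bounds the moments of $m_R(0)$ by those of $m_1(0)$. We have proved the following theorem.

**Theorem 1.** *For all $0<s<d$, $\beta>0$ and $N\ge2$,*
$$\mathrm E\exp\bigl(c\,m_1(0)^{(d-s)/(2d-s)}\bigr)\le C.$$
*Hence all moments of $u(0)$, $\nu_1(0)$ and $X(B_1)$ are bounded uniformly in $N$. For each Schwartz function $\varphi$, all moments of $R^{-s}\int\varphi(x/R)\,\nu(dx)$ are bounded uniformly in $N$ and $R\ge1$.*

## 4 Number variance

Section 4.1 applies Theorem 1. Sections 4.2 and 4.3 treat the three-dimensional Coulomb gas in two other geometries, by a shorter argument that does not need Proposition 2.

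### 4.1 The homogeneous case

Define the spectral measure $\sigma=\sum_{k\ne0}\mathrm E|c_k|^2\,\delta_k$. By stationarity and Parseval's identity,
$$\operatorname{Var}X(B_R)=\int|\widehat{1_{B_R}}|^2\,d\sigma. \tag{4.1}$$
The classical asymptotics of Bessel functions give
$$|\widehat{1_{B_R}}(k)|^2\le\frac{CR^{2d}}{(1+R|k|)^{d+1}},\qquad \frac1R\int_R^{2R}|\widehat{1_{B_r}}(k)|^2\,dr\ge\frac{cR^{2d}}{(1+R|k|)^{d+1}}. \tag{4.2}$$

*Low frequencies.* The Fourier coefficients of $u$ are $\Gamma(\alpha,|k|^2)|k|^{-2\alpha}c_k$. Theorem 1 therefore gives
$$\int_{|k|\le1}|k|^{-4\alpha}\,d\sigma\le C\,\mathrm Eu(0)^2\le C. \tag{4.3}$$

*High frequencies.* Let $K\ge1$ and $t=K^{-2}$, so that $p_{2t}\le K^dp_2$. Then
$$\sigma(B_K)\le e^2\,\mathrm E\nu_t(0)^2\le\frac{e^2}{N}\,\mathrm E\sum_{i,j}P_{2t}(x_i-x_j)\le e^2K^d\,\mathrm E(1+\nu_1(0))^2\le CK^d. \tag{4.4}$$
Hence $\int_{|k|>1}|k|^{-d-1}d\sigma\le C$.

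*Upper bound.* By (4.2), $|\widehat{1_{B_R}}(k)|^2\le CR^{2d-q}|k|^{-q}$ for every $q\in[0,d+1]$. Take $q=\min(4\alpha,d+1)$ for $|k|\le1$ and $q=d+1$ for $|k|>1$. Since $2d-4\alpha=2s$, this proves (1.1).

*Lower bound.* Choose a Fejér kernel $f\ge0$ with $f(0)\ge2$ and $\hat f(0)=1$, such that $0\le\hat f\le1$ and $\hat f$ is supported in a ball $B_K$, $K=K(d)$. Let $f_{\rm per}$ be its periodization. Keeping only the diagonal terms,
$$\sigma(B_K)\ge\int\hat f\,d\sigma=\frac1N\,\mathrm E\sum_{i,j}f_{\rm per}(x_i-x_j)-1\ge1.$$
By (4.1) and (4.2), the variance averaged over radii in $[R,2R]$ is at least $cR^{d-1}$ for $R\ge1$.

*Infinite volume.* The periodic processes have intensity one, so they form a tight family. Let $X_\infty$ be a limit in distribution along some sequence $N\to\infty$. It is stationary, so almost surely it has no point on a given sphere. By Theorem 1, all moments of $X(B_R)$ converge along the sequence. Both variance bounds therefore pass to $X_\infty$, which is hyperuniform if $s<d/2$.

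Let $s=d/2$, so that $4\alpha=d$. By (4.4), along a further subsequence $\sigma$ converges vaguely to a measure $\sigma_\infty$. By (4.3), $\int_{|k|<1}|k|^{-d}d\sigma_\infty<\infty$; in particular $\sigma_\infty$ has no atom at $0$. The tails are uniformly controlled by (4.4), so
$$R^{-d}\operatorname{Var}X_\infty(B_R)\le C\int\frac{R^d}{(1+R|k|)^{d+1}}\,\sigma_\infty(dk).$$
For $R\ge1$ the integrand is at most $\min(|k|^{-d},|k|^{-d-1})$, and it tends to zero for each $k\ne0$. Dominated convergence completes the proof of our main result.

**Theorem 2.** *Let $0<s<d$ and $\beta>0$. Let $X$ be the periodic Riesz gas with any $N\ge2$, or any of its infinite-volume limits. For all $R\ge1$,*
$$\operatorname{Var}X(B_R)\le CR^{\max(2s,\,d-1)},\qquad\frac1R\int_R^{2R}\operatorname{Var}X(B_r)\,dr\ge cR^{d-1}.$$
*If $s\le d/2$, every infinite-volume limit is hyperuniform. In particular, the three-dimensional Coulomb gas satisfies $\operatorname{Var}X(B_R)\le CR^2$ at every temperature, and this order is sharp.*

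The constants depend on $\beta$ only through $\min(\beta,1)$, so they are uniform as the temperature tends to zero.

### 4.2 The inhomogeneous case

Now let $g(x)=1/|x|$ on $\mathbb R^3$, and let $(x_1,\dots,x_N)$ have density proportional to
$$\exp\Bigl(-\beta\sum_{i<j}g(x_i-x_j)-\beta\sum_iV(x_i)\Bigr).$$
We write the external potential in the usual form $V=-g*\mu+\zeta+\text{constant}$, where $\mu$ is the equilibrium measure. We assume, for some constant $A$:

- (a) $\mu$ has compact support, mass $N$ and density at most $A$. Its density is at least $1/A$ on the ball $B_\ell$, where $\ell\ge\max(20,N^{1/3}/A)$.
- (b) $\zeta\ge0$ is finite, vanishes on the support of $\mu$, and satisfies $\int e^{-\beta\zeta/2}\le AN$.
- (c) $\zeta(y)\le\zeta(x)+A\bigl(1+\sqrt{\zeta(x)}\bigr)$ whenever $|x-y|\le2$.

For example, these hold for the harmonic trap $V=\frac{2\pi}3|x|^2$ and all large $N$, with $A$ independent of $N$. There $\mu$ is Lebesgue measure on a ball, and outside that ball the second radial derivative of $\zeta$ lies between $4\pi/3$ and $4\pi$.

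In this subsection constants depend on $A$ and $\beta$. Put
$$\nu=X-\mu,\qquad h=g*\nu,\qquad h_i=h-g(\,\cdot-x_i)\le h.$$
Given the other points, $x_i$ has density $e^{-\beta(h_i+\zeta)}/Z$ for a normalizing constant $Z$. This conditional density takes the place of (3.1).

*Moving a particle anywhere.* By (b), the conditional expectation of $e^{\beta(h_i+\zeta/2)(x_i)}$ is at most $AN/Z$. By (a) and (b), $\int e^{-\beta h}d\mu\le\int e^{-\beta h_i}d\mu\le AZ$. Hence
$$\mathrm E\int\exp\Bigl(\beta\bigl[h_i(x_i)+\tfrac12\zeta(x_i)-h(z)\bigr]\Bigr)\,\mu(dz)\le A^2N. \tag{4.5}$$

*Moving a particle nearby.* Write $\langle\cdot\rangle_i$ for the average over $B(x_i,2)$, and put
$$D_i=h_i+\zeta-(h_i+\zeta)(x_i),\qquad \eta_i=\langle(D_i)_-\rangle_i.$$
Fubini's theorem gives $\mathrm E\langle e^{-\beta D_i}\rangle_i=1$. By Jensen's inequality,
$$\mathrm E\,e^{\beta\eta_i}\le2. \tag{4.6}$$

Since $\Delta h_i\le4\pi A$, the mean value inequality gives $\langle h_i-h_i(x_i)\rangle_i\le C$. Together with (c), this yields
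$$\langle(h_i-h_i(x_i))_+\rangle_i\le\langle(h_i-h_i(x_i))_-\rangle_i+C\le\eta_i+C\bigl(1+\sqrt{\zeta(x_i)}\bigr).$$
Let $\omega$ be the uniform probability density on $B_1$, and let $\bar h=\omega*h$. If $y\in B(x_i,1)$, then $B(y,1)$ lies in $B(x_i,2)$ and has one eighth of its volume. As $\omega*g$ is bounded,
$$\sup_{B(x_i,1)}\bar h\le\Lambda_i:=h_i(x_i)+\tfrac12\zeta(x_i)+8\eta_i+C. \tag{4.7}$$

*Comparing locations with particles.* Let $\Phi$ be nondecreasing and $C^1$. We have $-\Delta\bar h=4\pi\,\omega*\nu$, and $\nabla\bar h=O(|x|^{-3})$ because $\nu$ has mass zero. Integration by parts gives
$$4\pi\int\Phi(\bar h)\,(\omega*\nu)=\int\Phi'(\bar h)\,|\nabla\bar h|^2\ge0.$$
By (4.7), it follows that $\int\Phi(\bar h)\,(\omega*\mu)\le\sum_i\Phi(\Lambda_i)$. Take $\Phi(t)=(t-h(z))_+^2$, integrate against $\mu(dz)$, and apply (4.5) and (4.6):
$$\mathrm E\iint(\bar h(y)-h(z))_+^2\,(\omega*\mu)(y)\,dy\,\mu(dz)\le CN^2.$$

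Write $U_j=B_{\ell-j}$. By (a), the same bound holds with Lebesgue measure on $U_1\times U_0$. By convexity we may then replace $h(z)$ by $\bar h(z)$ on $U_1\times U_1$. By symmetry in $y$ and $z$ we may drop the positive part. With $h_0$ the mean of $\bar h$ over $U_1$, this gives
$$\mathrm E\int_{U_1}(\bar h-h_0)^2\le CN. \tag{4.8}$$

*Removing the smoothing.* Let $\varphi\ge0$ be smooth, supported in the closed ball of radius $2$ and positive in its interior. Then
$$X(B(x,2))\le C\,\varphi*\omega*X(x)\le C+C\,|\Delta\varphi*(\bar h-h_0)(x)|.$$
So (4.8) implies $\mathrm E\int_{U_3}X(B(x,2))^2dx\le CN$.

By Newton's theorem, $h-\bar h=g_**\nu$, where $g_*=g-\omega*g$ is square integrable and supported in the unit ball. The function $g_**\mu$ is bounded, and
$$\int_{U_5}(g_**X)^2\le\|g_*\|_2^2\,\#\{(i,j):x_i,x_j\in U_4,\ |x_i-x_j|\le2\}\le C\int_{U_3}X(B(x,2))^2dx.$$
Hence $F=(h-h_0)1_{U_5}$ satisfies
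$$\mathrm E\|F\|_2^2\le CN. \tag{4.9}$$

*Counting.* Let $R\le\ell/4$. For almost every $x\in B_{\ell/2}$ we have $4\pi\,\nu(B(x,R))=-(1_{B_R}*\Delta F)(x)$. Furthermore,
$$|k|^2\,|\widehat{1_{B_R}}(k)|=4\pi\Bigl|\frac{\sin R|k|}{|k|}-R\cos R|k|\Bigr|\le8\pi R.$$
Plancherel's theorem and (4.9) now give the result.

**Theorem 3.** *Under* (a)–(c), *for every $\beta>0$ and $0<R\le\ell/4$,*
$$\frac1{|B_{\ell/2}|}\int_{B_{\ell/2}}\mathrm E\bigl(X(B(x,R))-\mu(B(x,R))\bigr)^2\,dx\le C(A,\beta)\,R^2.$$

### 4.3 The spherical case

Give $\mathbb S^3$ radius $r\ge1$ and volume $N=2\pi^2r^3$. The Coulomb kernel for two points at angle $\vartheta$ is
$$g=\frac{(\pi-\vartheta)\cot\vartheta+1}{\pi r}.$$
It satisfies $0\le g\le1/(r\vartheta)$ and $-\Delta g=4\pi(\delta-1/N)$. Consider the gas of $N$ points with this interaction and no external potential.

Take $\mu$ to be the volume measure, $\zeta=0$, $h=\sum_jg(\cdot,x_j)$, and $U_j=\mathbb S^3$ for all $j$. The proof of (4.9) then applies with geodesic balls, for the following reasons:

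- Convolution with a radial kernel commutes with $\Delta$.
- The volume ratio of balls of radii $2$ and $1$ is at most $8$.
- The mean value inequality follows from $\Delta h_i\le4\pi$ by the divergence theorem.
- The integration by parts has no boundary term.
- The kernel $g-\omega*g$ equals a bounded constant outside the unit ball. That constant may be subtracted, since doing so only changes $h_0$.

Thus $\mathrm E\int(h-h_0)^2\le CN$ for a random constant $h_0$.

Let $\mathcal C$ be a cap of angular radius $\vartheta$. The zonal function of degree $n-1$ is $\phi_n(\vartheta)=\sin n\vartheta/(n\sin\vartheta)$, and $|\phi_n'(\vartheta)|\le2/\sin\vartheta$. By the Funk–Hecke formula and the divergence theorem, the operator $F\mapsto1_{\mathcal C}*\Delta F$ multiplies harmonics of degree $n-1$ by $4\pi r\sin^2\vartheta\,\phi_n'(\vartheta)$. Its norm on $L^2$ is therefore at most $8\pi r\sin\vartheta$. By isotropy, averaging over the centre of the cap does not change the variance. This proves:

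**Theorem 4.** *For the Coulomb gas on $\mathbb S^3$ at unit intensity, every $\beta>0$ and every cap $\mathcal C$,*
$$\operatorname{Var}X(\mathcal C)\le C(\beta)\operatorname{area}(\partial\mathcal C).$$

## 5 Discussion

Theorem 2 determines the order of the number variance for $s\le(d-1)/2$. It assumes nothing about decay of correlations, so it covers any crystalline phase and any transition temperature. The upper bound uses the shape of the ball only through (4.2). It therefore also holds for dilates of a smooth convex body with positive curvature.

Several questions remain open.

- For $s>(d-1)/2$, the expected order is $R^{\max(s,d-1)}$, with a logarithm at $s=d-1$. Our bound is weaker. For the Coulomb gas it gives hyperuniformity but not the surface law when $d=4$, and neither when $d\ge5$.
- The lower bound is an average over radii. We do not prove that $R^{1-d}\operatorname{Var}X(B_R)$ converges, nor a central limit theorem, nor the large deviation exponents predicted in [8].
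- Theorem 3 averages over the centre. A bound for one prescribed ball in an inhomogeneous gas would need a further argument.

## Appendix A: Proof of Proposition 2

We may assume $x=0$. Write $\chi=\chi_R$ and $\|f\|^2=\int\chi f^2$. Constants here depend only on $d$ and $s$.

By (3.4), $c\chi\le p_t*\chi\le C\chi$ for $t\le R^2$. Jensen's inequality then gives
$$\|p_t*f\|\le C\|f\|\qquad(t\le R^2). \tag{A.1}$$

The main task is to bound the localized energy $\int\chi u\,d\nu$ from below. At scales much smaller than $R$ it is almost nonnegative. At the remaining scales it is quadratically small by (3.7).

### A.1 A commutator estimate

Let $n=6d$. For $0<t\le R^2$, define $E_t$ by
$$p_{t/2}*(\chi\nu)=\chi\,(\nu_{t/2}+E_t).$$
We claim that
$$\|E_t\|\le C(t/R^2)^{1/2}\,\|\nu_{t/4}\|+C(t/R^2)^{n/2}. \tag{A.2}$$

In the convolution at a point $z$, insert Taylor's formula
$$\chi(z-y)=\sum_{|j|<n}\frac{\partial^j\chi(z)}{j!}(-y)^j+\mathcal R(z,y).$$
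The term $j=0$ gives $\chi\nu_{t/2}$.

For $1\le|j|<n$, there is a polynomial $Q_j$ such that $y^jp_{t/2}(y)=t^{|j|/2}Q_j(\sqrt t\,\nabla)p_{t/2}(y)$. Since $|Q_j(\sqrt t\,\nabla)p_{t/4}|\le Cp_t$,
$$|(y^jp_{t/2})*\nu|=t^{|j|/2}\,\bigl|(Q_j(\sqrt t\,\nabla)p_{t/4})*\nu_{t/4}\bigr|\le Ct^{|j|/2}\,p_t*|\nu_{t/4}|.$$
By (3.4) and (A.1), these terms contribute at most $C(t/R^2)^{1/2}\|\nu_{t/4}\|$ to $\|E_t\|$.

For the remainder, (3.4) gives
$$p_{t/2}(y)\,|\mathcal R(z,y)|\le C(t/R^2)^{n/2}\chi(z)\,p_t(y).$$
Moreover $p_t*|\nu|\le\nu_t+2$, and $\|\nu_t\|\le C\|\nu_{t/4}\|$ by (A.1). This proves (A.2).

### A.2 Small scales

Put $\theta=a^{1/(4d)}$ and $\tau=\theta R^2$. Then $2\le\tau\le R^2$ and $\theta^n=a^{3/2}$. For $1\le t\le\tau$, (A.2) gives
$$\int\chi\nu_t\,d\nu=\int\chi\,(\nu_{t/2}+E_t)\,\nu_{t/2}\ge\tfrac12\|\nu_{t/2}\|^2-\tfrac12\|E_t\|^2\ge\tfrac12\|\nu_{t/2}\|^2-C\theta\|\nu_{t/4}\|^2-C\theta^n .$$

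Let $I=\int_1^\tau\|\nu_{t/2}\|^2t^{\alpha-1}dt$, which is finite. We have
$$\int_1^\tau\|\nu_{t/4}\|^2\,t^{\alpha-1}dt\le C(I+1).$$
On $[2,\tau]$ this follows by substituting $t/2$ for $t$. On $[1,2]$ it follows from $0\le1+\nu_{t/4}\le2^{d/2}(1+\nu_{t/2})$.

If $a_0$ is small enough, the term $C\theta I$ is absorbed by $I/2$, and we obtain
$$\int_1^\tau\Bigl(\int\chi\nu_t\,d\nu\Bigr)t^{\alpha-1}dt\ge-C-Ca^{3/2}R^{2\alpha}. \tag{A.3}$$

### A.3 Large scales

Since $\int\chi(y)(1+|y|/R)^{\alpha/2}dy\le C$, the hypothesis (3.7) and (3.3) give
$$\|m_r\|\le C(R/r)^d\,aR^{2\alpha}\qquad(r\le R). \tag{A.4}$$
By (3.5) and (3.6), it follows that
$$\|\nu_{\tau/4}\|\le C\theta^{-\alpha-d/2}a,\qquad\|\tilde u_\tau\|\le C\theta^{-d/2}aR^{2\alpha}.$$
Using (A.1) and (A.2),
$$\Bigl|\int\chi\,(p_{\tau/2}*\tilde u_\tau)\,d\nu\Bigr|=\Bigl|\int\chi\,(\nu_{\tau/2}+E_\tau)\,\tilde u_\tau\Bigr|\le C\bigl(\theta^{-\alpha-d}a^2+\theta^{(n-d)/2}a\bigr)R^{2\alpha}.$$
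Both terms in the bracket are at most $a^{3/2}$, because $\alpha\le d$, $n=6d$ and $\theta^{4d}=a$. Together with (3.6) and (A.3), this gives
$$\int\chi u\,d\nu\ge-C-Ca^{3/2}R^{2\alpha}. \tag{A.5}$$

### A.4 Conclusion

By (3.5) and (A.4),
$$\int\chi\,dX\le C\int(p_{R^2}*\chi)\,dX=C\int\chi\,(1+\nu_{R^2})\le C,$$
which is the first assertion. It also gives
$$\int\chi v=\int_0^1\Bigl(\int p_t*\chi\,dX\Bigr)t^{\alpha-1}dt\le C.$$
Finally, $|h|=h+2h_-$, $h\le u+v$ and $dx=X-\nu$. Therefore
$$m_R(0)\le\int\chi u\,dX-\int\chi u\,d\nu+\int\chi v+2\int\chi h_-,$$
and (3.8) follows from (A.5). ∎

## References

[1] S. Armstrong and S. Serfaty. Local laws and rigidity for Coulomb gases at any temperature. *Ann. Probab.* 49, 2021.

[2] J. Beck. Irregularities of distribution I. *Acta Math.* 159, 1987.

[3] J. Boursier. Optimal local laws and CLT for the circular Riesz gas. arXiv:2112.05881.

[4] S. Chatterjee. Rigidity of the three-dimensional hierarchical Coulomb gas. *Probab. Theory Related Fields* 175, 2019.

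[5] D. Dereudre and T. Vasseur. Number-rigidity and β-circular Riesz gas. *Ann. Probab.* 51, 2023.

[6] S. Ganguly and S. Sarkar. Ground states and hyperuniformity of the hierarchical Coulomb gas in all dimensions. *Probab. Theory Related Fields* 177, 2020.

[7] J. Z. Imbrie. Debye screening for jellium and other Coulomb systems. *Comm. Math. Phys.* 87, 1983.

[8] B. Jancovici, J. L. Lebowitz and G. Manificat. Large charge fluctuations in classical Coulomb systems. *J. Stat. Phys.* 72, 1993.

[9] R. Lachièze-Rey. Hyperuniform random measures, transport and rigidity. arXiv:2510.18392.

[10] R. Lachièze-Rey. From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes. arXiv:2606.22940.

[11] T. Leblé. The two-dimensional one-component plasma is hyperuniform. arXiv:2104.05109.

[12] M. Lewin. Coulomb and Riesz gases: the known and the unknown. *J. Math. Phys.* 63, 2022.

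[13] Ph. A. Martin and T. Yalcin. The charge fluctuations in classical Coulomb systems. *J. Stat. Phys.* 22, 1980.

[14] J. Møller and E. Rubak. Functional summary statistics for point processes on the sphere with an application to determinantal point processes. arXiv:1601.03448.

[15] H. L. Montgomery. *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis.* Amer. Math. Soc., 1994.

[16] L. Peilen and S. Serfaty. Local laws and fluctuations for super-Coulombic Riesz gases. Preprint, 2025.

[17] S. Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. *Ann. Inst. Henri Poincaré Probab. Stat.* 59, 2023.

[18] M. Sodin, A. Wennman and O. Yakir. The random Weierstrass zeta function I. *J. Stat. Phys.* 190, 2023.

[19] E. Thoma. Overcrowding and separation estimates for the Coulomb gas. *Comm. Pure Appl. Math.* 77, 2024.

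[20] B. Widom. Some topics in the theory of fluids. *J. Chem. Phys.* 39, 1963.
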